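\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}{Question}
\newtheorem{result}{Theorem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\rf}{\mathrm{Rf}}
\newcommand{\inv}{^{-1}}

\title{Residual finiteness growth of automorphism groups of free groups}
\author{Claude}
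\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bradford and Vandeputte realised a wide range of fast growing functions as residual finiteness growth functions, using groups designed for that purpose. In this paper we show that fast growth already occurs in a classical family. There is a constant $c>0$ such that $\Aut(F_k)$ for $k\geq5$, and $\Out(F_k)$ for $k\geq 6$, have residual finiteness growth at least $\exp(n^c)$. This is a quantitative form, for finite quotients, of the theorem of Formanek and Procesi that these groups are not linear. The proof produces a single non-trivial word, of length polynomial in $\log m$, that lies in every characteristic subgroup of $F_k$ of index at most $m$. This is optimal up to the degree of the polynomial. We also obtain an explicit torsion-free finitely presented group whose residual finiteness growth lies between $\exp(n^c)$ and $\exp(n^C)$.
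\end{abstract}

\section{Introduction}

How large must a finite quotient of a group be before it sees a given element? For a finitely generated residually finite group $G$, Bou-Rabee \cite{BR} recorded the answer in the residual finiteness growth function $\rf_G$. Its value at $n$ is the least $m$ such that each non-trivial element of word norm at most $n$ survives in some quotient of order at most $m$. We write $f\prec g$ if $f(n)\leq g(an)$ for some constant $a$ and all $n$.

Finitely generated linear groups have at most polynomial residual finiteness growth \cite{BM15}. This covers most of the groups for which the function has been estimated, see the survey \cite{DFP}. A notable exception is the first Grigorchuk group, for which it is exponential \cite{BR}.

Other examples of fast growth come from constructions made for the purpose. Bou-Rabee and Seward \cite{BS} showed that $\rf_G$ can be arbitrarily large, and Kharlampovich, Myasnikov and Sapir \cite{KMS} exceeded any given recursive function with a finitely presented solvable group. Bradford \cite{Bradford} prescribed $\rf_G$ within a large class of functions, and Vandeputte \cite{V24} prescribed the conjugacy separability growth along with it. Further constructions appear in \cite{Dar,V25}. Vandeputte pointed out in \cite{V24} that the earlier constructions all rely on torsion subgroups, and asked what can happen without torsion.

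In this article we consider the groups $\Aut(F_k)$ and $\Out(F_k)$, where $F_k$ is free of rank $k$. They are residually finite by theorems of Baumslag \cite{Bau} and Grossman \cite{Gro}. The group $\Aut(F_2)$ is linear \cite{DFG,Kra}, so its residual finiteness growth is at most polynomial. Formanek and Procesi \cite{FP} proved that $\Aut(F_k)$ is not linear for $k\geq3$. Bou-Rabee and McReynolds \cite{BM16}, and Koberda and Pengitore \cite{KP} for automorphism groups, related linearity to polynomial growth for restricted classes of quotients. We know of no earlier explicit superpolynomial lower bound for $\rf_{\Aut(F_k)}$. We prove the following.

\begin{result}\label{thm:aut}
There is a constant $c>0$ such that
\[
\rf_{\Aut(F_k)}(n)\succ\exp(n^c)\quad\text{for }k\geq5,\qquad
\rf_{\Out(F_k)}(n)\succ\exp(n^c)\quad\text{for }k\geq6.
\]
\end{result}

The elements that are hard to detect are inner automorphisms. A finite quotient of $\Aut(F_k)$ restricts on these to a quotient of $F_k$ by a characteristic subgroup. Let $\rf^{\mathrm{ch}}_{F_k}$ be defined like $\rf_{F_k}$, but allowing only quotients by characteristic subgroups. For $k=2$ this function is at most polynomial, again because $\Aut(F_2)$ is linear. In higher rank we determine its logarithm up to a power.

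\begin{result}\label{thm:char}
There are constants $c,C>0$ such that the following holds for all $k\geq5$. For every integer $D\geq2$, some non-trivial word of length at most $D^C$ lies in all characteristic subgroups of $F_k$ of index at most $2^D$. Moreover
\[
\exp(n^c)\prec\rf^{\mathrm{ch}}_{F_k}(n)\prec\exp(n^{3k+1}).
\]
\end{result}

The proof only uses inner and triangular automorphisms. For the group that these generate, the lower bound is matched by an upper bound of the same shape. This gives an example in the setting of Vandeputte's question.

\begin{result}\label{thm:tf}
There is a torsion-free finitely presented group $\Lambda$, an iterated semidirect product of free groups of ranks $5,4,3,2,1$, and there are constants $c,C>0$, such that
\[
\exp(n^c)\prec\rf_\Lambda(n)\prec\exp(n^C).
\]
\end{result}

The difficulty is that a group of order $2^D$ may involve $\PSL_d(q)$ with $d$ of order $\sqrt D$, or with $q$ exponential in $D$. Such groups satisfy no short laws, and for $k=2$ simple groups over large fields do occur as characteristic quotients \cite{CLT}. The Formanek--Procesi theorem concerns a fixed representation and gives no usable bound here. We start from the same relation as they do, but replace their use of algebraic groups by two arguments on composition factors. The first gives up one generator of $F_k$ and bounds $d$ by a multiple of $\log D$. The second gives up two more generators and bounds $q$ by $D$. The remaining two generators then satisfy a short law. The proof depends on the classification of finite simple groups.

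We do not determine $\rf_{\Aut(F_k)}$ completely. Our constant $c$ is small and our upper bound is doubly exponential. For $k=4$ we obtain a weaker lower bound, and for $k=3$ none.

Section \ref{sec:prelim} collects background. In Section \ref{sec:triangular} we introduce the triangular automorphisms and prove the upper bounds. Sections \ref{sec:width} and \ref{sec:field} contain the two main arguments. In Section \ref{sec:word} we construct the word and deduce the three theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Logarithms are to base $2$. The letter $C$ denotes an absolute constant, which may change from one occurrence to the next. The group $F_k$ has basis $x_1,\dots,x_k$, and we regard $F_j$ as a subgroup of $F_k$ for $j\leq k$. Automorphisms act from the left, and $[g,h]=ghg\inv h\inv$.

A \textbf{section} of a group is a quotient of a subgroup. By a \textbf{simple group} we mean a finite non-abelian simple group. The solvable radical of a finite group $X$ is denoted $R(X)$. The socle of $X/R(X)$ is a direct product of simple groups and has trivial centraliser in $X/R(X)$. All modules are finite-dimensional over an algebraically closed field, of any characteristic. In particular, an irreducible module for a direct product is a tensor product of irreducible modules for the factors.

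The \textbf{balanced commutator} of one element is that element. The balanced commutator of a list of $2^{r+1}$ elements is the commutator of the balanced commutators of its two halves. A balanced commutator of $2^r$ words of length at most $\ell$ has length at most $4^r\ell$, and lies in the $r$th derived subgroup of the group they generate. It is trivial if one of the entries is trivial. It is non-trivial if the entries form a basis of a free group.

\subsection{Separability}

Let $G$ be residually finite with a fixed finite generating set. The \textbf{depth} of $g\neq1$ is the least index of a normal subgroup not containing $g$. Thus $\rf_G(n)$ is the largest depth of a non-trivial element of word norm at most $n$.

\begin{lemma}[\cite{BR}]\label{lem:basic}
If $H$ is a finitely generated subgroup of $G$, then $\rf_H\prec\rf_G$, for any finite generating sets. Furthermore $\rf_{F_k}(n)\prec n^3$.
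\end{lemma}

\subsection{Finite groups}

We measure the complexity of a finite group by two parameters.

\begin{definition}
The \textbf{width} $\omega(X)$ of a finite group $X$ is the largest $l$ such that some subgroup of $X$ has a chief factor which is a direct product of $l$ simple groups. We put $\omega(X)=0$ if $X$ is solvable. The \textbf{field size} $\beta(X)$ is the largest $q$ such that $\PSL_2(q)$ or the Suzuki group $\Sz(q)$ is a section of $X$. We put $\beta(X)=2$ if there is no such $q$.
\end{definition}

Neither parameter increases on passing to a section, and $\omega(X)\leq\log|X|$. The next lemma is read off from the classification of finite simple groups, see Appendix \ref{sec:simple}.

\begin{lemma}\label{lem:simple}
Let $S$ be a simple group.
\begin{enumerate}[label=(\alph*)]
\item $\Out(S)$ is solvable of order at most $C\log|S|$.
\item Over some field, $S$ has a faithful module of dimension at most $C\omega(S)^2$.
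\item Every automorphism of $S$ has order at most $(2^{\omega(S)}\beta(S))^C$.
\end{enumerate}
\end{lemma}

We also use two published bounds.

\begin{theorem}[\cite{GPRV}]\label{thm:GPRV}
A primitive permutation group of degree $m\geq2$ has composition length at most $\frac83\log m$.
\end{theorem}

\begin{theorem}[\cite{Gla}]\label{thm:glasby}
A solvable group of order at most $2^D$, where $D\geq2$, has derived length at most $C\log D$.
\end{theorem}

We finish with two standard observations.

\begin{lemma}\label{lem:kernels}
Let $\pi$ be a homomorphism from a group $M$ onto a simple group $S$. Let $K_1,\dots,K_r$ be normal subgroups of $M$ such that $\pi(K_1\cap\dots\cap K_r)$ is solvable. Then $\pi(K_j)=1$ for some $j$.
\end{lemma}
\begin{proof}
Each $\pi(K_j)$ is $1$ or $S$. If two normal subgroups both map onto $S$, then so does their commutator, and hence so does their intersection.
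\end{proof}

\begin{lemma}\label{lem:primitive}
Let $X\leq\GL_n$ be a finite irreducible primitive linear group with centre $Z$. Then every abelian normal subgroup of $X$ lies in $Z$, and every abelian normal subgroup of $X/Z$ has order at most $n^2$.
\end{lemma}
\begin{proof}
By Clifford's theorem and primitivity, normal subgroups of $X$ act homogeneously. Abelian normal subgroups are therefore scalar. Let $Y/Z$ be an abelian normal subgroup of $X/Z$. The centre of $Y$ is abelian and normal in $X$, so it equals $Z$. Each matrix $y\in Y$ is an eigenvector for the conjugation action of $Y$, with character $y'\mapsto[y',y]$. Distinct cosets of $Z$ give distinct characters. Coset representatives are thus linearly independent $n\times n$ matrices.
\end{proof}

\section{Triangular automorphisms}\label{sec:triangular}

For $g\in F_k$ let $\iota(g)$ be the automorphism $z\mapsto gzg\inv$. For $j\leq k$ and $g\in F_{j-1}$, let $\rho_j(g)$ be the automorphism that sends $x_j$ to $x_jg$ and fixes the other generators. Both $\iota$ and $\rho_j$ are injective homomorphisms when $k\geq 2$. Put
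\[
T_k=\langle\rho_j(x_i)\mid i<j\leq k\rangle,\qquad \Lambda_k=\iota(F_k)T_k\leq\Aut(F_k).
\]
The first of the following relations is the one used by Formanek and Procesi \cite{FP}.

\begin{lemma}\label{lem:relations}
The groups $\iota(F_{k-1})$ and $\rho_k(F_{k-1})$ commute, and
\begin{equation}\label{eq:FP}
\iota(x_k)\inv\rho_k(g)\iota(x_k)=\iota(g)\rho_k(g)\qquad(g\in F_{k-1}).
\end{equation}
The images of $F_{k-2}$ under $\iota$, $\rho_{k-1}$ and $\rho_k$ commute pairwise. The element $\iota(x_k)$ centralises $\rho_{k-1}(F_{k-2})$. The element $\tau=\rho_k(x_{k-1})$ centralises $\iota(F_{k-2})$, and
\begin{equation}\label{eq:merge}
\tau\inv\rho_{k-1}(g)\tau=\rho_{k-1}(g)\rho_k(g)\qquad(g\in F_{k-2}).
\end{equation}
\end{lemma}
\begin{proof}
For any automorphism $\varphi$ we have $\varphi\iota(z)\varphi\inv=\iota(\varphi(z))$. This gives the commutation statements that involve $\iota$. It also gives $\rho_k(g)\iota(x_k)\rho_k(g)\inv=\iota(x_k)\iota(g)$, which is \eqref{eq:FP}. It is clear that $\rho_{k-1}(F_{k-2})$ and $\rho_k(F_{k-2})$ commute. Finally, the left side of \eqref{eq:merge} fixes $F_{k-2}$, sends $x_{k-1}$ to $x_{k-1}g$, and sends $x_k$ to $\tau\inv(x_kx_{k-1}g)=x_kg$.
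\end{proof}

An \textbf{invariant quotient} of $F_k$ is a finite group $P_k=F_k/N$ with $N$ invariant under $T_k$. We write $P_j$ for the image of $F_j$ in $P_k$. Since $T_j$ embeds in $T_k$ by fixing the last generators, $P_j$ is an invariant quotient of $F_j$.

The group $\Lambda_k$ acts on $P_k$. The automorphisms induced by $\iota(g)$ and $\rho_j(g)$ depend only on the image of $g$ in $P_k$, and we keep the same names for them. Let $S$ be a simple group that occurs $m\geq1$ times in the socle of $P_k/R(P_k)$. The product of these $m$ factors is characteristic, so we obtain a homomorphism
\[
\Lambda_k\longrightarrow\Aut(S^m)=\Aut(S)\wr\Sym(m).
\]
We call it the \textbf{socle action} of type $S$. If $g\in P_k$ and $\iota(g)$ is trivial in every socle action, then $g\in R(P_k)$.

The upper bounds in our theorems come from keeping track of sizes in Baumslag's argument \cite{Bau}.

\begin{proposition}\label{prop:upper}
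For $k\geq2$ we have $\rf^{\mathrm{ch}}_{F_k}(n)\prec\exp(n^{3k+1})$ and $\rf_{\Aut(F_k)}(n)\prec\exp(\exp(n))$. Furthermore $\rf_{\Lambda_5}(n)\prec\exp(n^C)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:basic}, a non-trivial word $w$ of length $\ell$ survives in a group $B$ of order $O_k(\ell^3)$. Let $N$ be the intersection of the kernels of all homomorphisms $F_k\to B$. This is a characteristic subgroup of index at most $|B|^{|B|^k}$ that does not contain $w$. The first bound follows.

If $\varphi\neq1$ is an automorphism, apply this to a non-trivial word $w=x_j\inv\varphi(x_j)$. Then $\varphi$ has non-trivial image in $\Aut(F_k/N)$, a group of order at most $|F_k/N|^k$. If $\varphi$ has word norm $n$, then $\ell$ is at most exponential in $n$. This gives the second bound.

For the third it suffices to show that $\ell\leq Cn^5$ when $\varphi$ has word norm $n$ in $\Lambda_5$. Applying $\rho_j(x_i)^{\pm1}$ to a word increases the number of letters $x_i^{\pm1}$ by at most the number of letters $x_j^{\pm1}$, where $j>i$. By induction, the image of a generator after $n$ such steps has at most $(n+1)^{5-i}$ letters $x_i^{\pm1}$. We can therefore write $\varphi=\iota(u)\psi$, where $\psi\in T_5$ sends generators to words of length at most $5(n+1)^4$ and $u$ has length at most $5n(n+1)^4$.
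\end{proof}

\section{Bound on the width}\label{sec:width}

In this section we show that $P_{k-1}$ has small width. We first check that a single irreducible module cannot account for many simple quotients.

\begin{lemma}\label{lem:fewquotients}
Suppose that a finite irreducible group $X\leq\GL_n$ maps onto a direct product $S_1\times\dots\times S_l$ of simple groups. Then $l\leq8\log n$.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Write $\pi_i:X\to S_i$ for the projections.

Suppose first that $X$ is imprimitive. Choose a decomposition $U_1\oplus\dots\oplus U_m$ that is permuted by $X$, with $m\geq2$ minimal. The action on the summands is then primitive. Let $N$ be its kernel and let $J$ be the set of $i$ with $\pi_i(N)=S_i$. Theorem \ref{thm:GPRV} gives $l-|J|\leq\frac83\log m$. As $N$ is normal in $X$, it maps onto $\prod_{i\in J}S_i$.

The stabiliser $X_1$ of $U_1$ acts irreducibly on $U_1$. Let $L$ be the kernel of this action and let $i\in J$. The kernels of $N$ on the summands $U_j$ are conjugate in $X$ and intersect trivially. By Lemma \ref{lem:kernels}, $\pi_i$ kills one of them and hence all of them. In particular $\pi_i$ kills $L\cap N$, which contains $[L,N]$. So $\pi_i(L)$ is central in $S_i$ and is thus trivial. It follows that $X_1/L$ maps onto $\prod_{i\in J}S_i$. By induction $|J|\leq8\log(n/m)$, and therefore $l\leq 8\log n$.

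Now suppose that $X$ is primitive, with centre $Z$. We bound the number of non-abelian composition factors of $X$. Write the socle of $X/Z$ as $Y/Z=A\times B$, where $A$ is abelian and $B$ is a product of $b$ simple groups. By Lemma \ref{lem:primitive} the centre of $Y$ is $Z$. The normal subgroup $C_X(Y)/Z$ therefore meets the socle trivially, so $C_X(Y)=Z$. Taking commutators embeds $C_X(Y/Z)/C_X(Y)$ in $\Hom(Y,Z)$. Hence $C_X(Y/Z)$ is solvable, and it suffices to consider the groups that $X$ induces on $A$ and on $B$.

We have $|A|\leq n^2$ by Lemma \ref{lem:primitive}. Write $A$ as a direct product of minimal normal subgroups $A_j$ of $X/Z$. The affine group $A_j\rtimes X/C_X(A_j)$ is primitive of degree $|A_j|$. By Theorem \ref{thm:GPRV}, the group induced on $A$ has composition length at most $\frac83\log|A|\leq\frac{16}3\log n$.

The derived subgroup of the preimage of $B$ is a central product of $b$ quasisimple groups. It acts faithfully and homogeneously, so its irreducible constituent is a tensor product of $b$ modules of dimension at least $2$. Thus $b\leq\log n$. By Lemma \ref{lem:simple}(a), the non-abelian composition factors of the group induced on $B$ are the $b$ factors of $B$ and those of a subgroup of $\Sym(b)$. There are at most $b$ of the latter, since simple groups have even order and $2^{b+1}$ does not divide $b!$. Altogether $l\leq(\frac{16}3+2)\log n$.
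\end{proof}

Relation \eqref{eq:FP} says that a certain tensor product has the same composition factors as a multiple of one of its factors. We show that this is impossible when many simple groups are permuted transitively, because the tensor product would involve too many of them.

\begin{proposition}\label{prop:width}
Let $P_k$ be an invariant quotient of $F_k$ of order at most $2^D$, where $D\geq2$. Then $\omega(P_{k-1})\leq C\log D$.
\end{proposition}
\begin{proof}
Let $H\leq P_{k-1}$ have a chief factor $M/K=S_1\times\dots\times S_l$ with the $S_i$ simple. Let $\pi_i:M\to S_i$ be the projections. Conjugation by $H$ permutes their kernels transitively.

The kernels of $\iota|_M$ in the socle actions of $P_k$ have solvable intersection. By Lemma \ref{lem:kernels}, one of them is killed by $\pi_1$. Fix the corresponding socle action, with target $\Aut(S)\wr\Sym(m)$. Inducing a faithful module of $S$ to $\Aut(S)$ and taking $m$ copies gives a faithful module $V$ for this wreath product. As $m$, $\log|S|$ and $\omega(S)$ are at most $D$, Lemma \ref{lem:simple} allows us to take $\dim V\leq CD^4$.

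For an irreducible $M$-module $U$ put
\[
I(U)=\{i\mid \ker U\leq\ker\pi_i\}.
\]
By Lemma \ref{lem:fewquotients} we have $|I(U)|\leq8\log\dim U$.

\emph{Claim. If $U$ and $W$ are irreducible $M$-modules and $E$ is a composition factor of $U\otimes W$, then $I(E)$ contains the symmetric difference of $I(U)$ and $I(W)$.}

By symmetry it suffices to consider $i\in I(U)\setminus I(W)$. Suppose that $i\notin I(E)$. By Lemma \ref{lem:kernels}, the normal subgroup $L=\ker W\cap\ker E$ maps onto $S_i$. The restriction of $U\otimes W$ to $L$ is a multiple of $U|_L$, and it has a trivial composition factor. By Clifford's theorem $L$ acts trivially on $U$. This contradicts $i\in I(U)$ and proves the claim.

The commuting actions $\rho_k$ and $\iota$ make $V$ an $(M\times M)$-module. List its composition factors as $U_a\otimes W_a$, where $U_a$ belongs to $\rho_k$ and $W_a$ to $\iota$, and put $d_a=\dim U_a\dim W_a$. The intersection of the kernels of the $W_a$ has unipotent image under $\iota$. By our choice of socle action it thus has solvable image under $\pi_1$. So Lemma \ref{lem:kernels} shows that some $I(W_a)$ is non-empty.

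By \eqref{eq:FP}, the actions $g\mapsto\rho_k(g)$ and $g\mapsto\iota(g)\rho_k(g)$ of $M$ on $V$ are isomorphic. We sum $\dim E\cdot|I(E)|$ over the composition factors $E$ of each. The claim gives
\[
\sum_ad_a|I(U_a)|\geq\sum_ad_a\bigl(|I(U_a)|+|I(W_a)|-2|I(U_a)\cap I(W_a)|\bigr),
\]
that is,
\begin{equation}\label{eq:count}
\sum_ad_a|I(W_a)|\leq2\sum_ad_a|I(U_a)\cap I(W_a)|.
\end{equation}
For $h\in H$ the operator $\iota(h)$ centralises $\rho_k(M)$ and normalises $\iota(M)$. The list of pairs $(U_a,W_a)$ is therefore unchanged, up to order, if every $W_a$ is twisted by $h$ and the $U_a$ are left alone. The twist moves $I(W_a)$ according to the transitive action of $H$ on $\{1,\dots,l\}$. Averaging over $H$, the right side of \eqref{eq:count} equals
\[
\frac2l\sum_ad_a|I(U_a)||I(W_a)|\leq\frac{16\log\dim V}{l}\sum_ad_a|I(W_a)|.
\]
The last sum is positive, so $l\leq16\log\dim V\leq C\log D$.
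\end{proof}

\section{Bound on the field size}\label{sec:field}

\subsection{Small modules of groups of rank one}

In this subsection and the next, $n\geq2$ is an integer and $s=\lceil\log n\rceil$. Let $S_0$ be $\PSL_2(q)$ or $\Sz(q)$, where $q=p^f$ with $p$ prime and $q>\max(n^2,11)$. We use the following classical facts, for which see \cite[Chapter 5]{KL} and \cite{LS,Suz}.
\begin{itemize}
\item Every proper subgroup of $S_0$ has index greater than $q$.
\item The universal perfect central extension $\hat S_0$ of $S_0$ is $\SL_2(q)$ or $\Sz(q)$ respectively.
\item In characteristic other than $p$, a non-trivial projective representation of $S_0$ has dimension at least $(q-1)/2$, which is greater than $n$.
\end{itemize}

A \textbf{minimal cover} of $S_0$ is a finite group $H$ with a surjection onto $S_0$ under which no proper subgroup surjects. Such a group is perfect. The kernel $K$ lies in every maximal subgroup of $H$. Hence $K$ is nilpotent, and $H$ acts trivially on every set of at most $q$ points. The next argument is in the spirit of Feit and Tits \cite{FT}.

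\begin{lemma}\label{lem:cover}
Let $U$ be a non-trivial irreducible module of dimension at most $n$ for a minimal cover $H$ of $S_0$. Then the field has characteristic $p$, and $U$ factors through $H/[H,K]$, which is a quotient of $\hat S_0$.
\end{lemma}
\begin{proof}
The image $X$ of $H$ in $\GL(U)$ is primitive, because $n\leq q$. Let $Z$ be its centre. Suppose that the image of $K$ is not central. Since $K$ is nilpotent, $X/Z$ then has a non-trivial abelian normal subgroup $Y/Z$. By Lemma \ref{lem:primitive} its order is at most $n^2$, so $H$ acts trivially on it. Thus $[X,Y]\leq Z$. As $X$ is perfect, the three subgroups lemma gives $[X,Y]=1$, a contradiction.

So $K$ acts by scalars and $U$ is a non-trivial projective representation of $S_0$. This determines the characteristic. Finally, $H/[H,K]$ is a perfect central extension of $S_0$.
\end{proof}

The irreducible $\hat S_0$-modules in characteristic $p$ are given by Steinberg's tensor product theorem \cite{Ste}. Let $E$ be the natural module and $E^{(i)}$ its $i$th Frobenius twist. For $\SL_2(q)$ the irreducible modules are $\bigotimes_{i\in\ZZ/f}\Sym^{c_i}E^{(i)}$ with $0\leq c_i<p$. For $\Sz(q)$, where $f=2r+1$ and $\dim E=4$, they are $\bigotimes_{i\in J}E^{(i)}$ with $J\subseteq\ZZ/f$. In this second case we put $c_i=1_J(i)+1_J(i-r)$. In both cases we write $c(U)=(c_i)_{i\in\ZZ/f}$.

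Fix a generator $\zeta$ of $\FF_q^\times$. Let $g_0\in\hat S_0$ be the diagonal element whose eigenvalues on $E$ are $\zeta^{\pm1}$ in the first case, and $\zeta^{\pm2^r},\zeta^{\pm(2^r+1)}$ in the second. A \textbf{weight} of $U$ is a residue $z\in\ZZ/(q-1)$ such that $\zeta^z$ is an eigenvalue of $g_0$ on $U$. For an integer vector $c=(c_i)_{i\in\ZZ/f}$ put
\[
[c]=\sum_ic_ip^i\in\ZZ/(q-1).
\]
If $U$ is irreducible of dimension at most $n$, the description above shows the following.
\begin{enumerate}[label=(W\arabic*)]
\item The entries of $c(U)$ lie between $0$ and $n$, and at most $s$ of them are non-zero.\label{W1}
\item The residue $[c(U)]$ is a weight of $U$. Every weight of $U$ has the form $[e]$ with $|e_i|\leq c(U)_i$ for all $i$.\label{W2}
\item The weights, counted with multiplicity, are invariant under $z\mapsto-z$. If $U$ is non-trivial then some weight is non-zero, as $g_0$ is not central.\label{W3}
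\end{enumerate}

We need to detect whether a vector has non-zero entries just below a given position. For $i\in\ZZ/f$ define a faithful character of $\ZZ/(q-1)$ and a real linear form by
\[
\chi_i(z)=\exp\Bigl(2\pi\sqrt{-1}\,\frac{p^{f-i}z}{q-1}\Bigr),\qquad
h_i(c)=\frac1{q-1}\sum_{d=1}^fc_{i-d}\,p^{f-d}.
\]
Direct computation gives
\begin{equation}\label{eq:h}
\chi_i([c])=\exp\bigl(2\pi\sqrt{-1}\,h_i(c)\bigr),\qquad p\,h_{i+1}(c)=h_i(c)+c_i.
\end{equation}
If the entries of $c$ lie between $0$ and $m$, then
\begin{equation}\label{eq:decay}
0\leq h_i(c)\leq\frac m{p-1},\qquad\text{and}\qquad h_i(c)\leq p^{-L}m\ \text{ if }c_{i-1}=\dots=c_{i-L}=0.
\end{equation}
Finally, $|h_i(e)|\leq h_i(c)$ whenever $|e_j|\leq c_j$ for all $j$.

\subsection{Three commuting actions}

We now use both relations of Lemma \ref{lem:relations}. The first produces a module with a non-zero digit near any prescribed position. The second accumulates these digits in a single weight. When $f$ is large, the result has more digits than \ref{W1} allows.

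\begin{proposition}\label{prop:field}
Let $H$ be a minimal cover of $S_0$, and let $\iota,\rho,\sigma:H\to\GL(V)$ be representations with pairwise commuting images. Suppose that all their composition factors have dimension at most $n$, and that $\iota$ is non-trivial. Suppose further that there are $\upsilon,\tau\in\GL(V)$ such that $\upsilon$ centralises $\rho(H)$, $\tau$ centralises $\iota(H)$, and
\[
\upsilon\inv\sigma(h)\upsilon=\iota(h)\sigma(h),\qquad\tau\inv\rho(h)\tau=\rho(h)\sigma(h)\qquad(h\in H).
\]
Then $\log q\leq C(\log n)^7$.
\end{proposition}
\begin{proof}
Since $H$ is perfect, $\iota$ has a non-trivial composition factor. By Lemma \ref{lem:cover} the field has characteristic $p$, and all composition factors are $\hat S_0$-modules. Choose $g\in H$, of order prime to $p$, with the same image in $H/[H,K]$ as $g_0$. The operators $\iota(g),\rho(g),\sigma(g)$ are simultaneously diagonalisable, and their eigenvalues are powers of $\zeta$.

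Let $V_z$ be the $\zeta^z$-eigenspace of $\rho(g)$. It is invariant under $\iota(H)$, $\sigma(H)$ and $\upsilon$. Call $z$ \emph{active} if $\iota$ has a non-trivial composition factor on $V_z$. An active residue is in particular a weight of a composition factor of $\rho$. The pair $(\rho,\iota)$ has a composition factor $U_0\otimes W$ on $V$ with $W$ non-trivial. By \ref{W2}, $[c(U_0)]$ is active.

\emph{Claim. If $z$ is active and $i\in\ZZ/f$, then there is an irreducible module $U$ of dimension at most $n$ such that $h_i(c(U))\geq\frac14$ and $z+[c(U)]$ is active.}

List the composition factors of the pair $(\sigma,\iota)$ on $V_z$ as $Y_a\otimes W_a$. Let $\lambda_a$ and $\mu_a$ be the sums of $\chi_i$ over the weights of $Y_a$ and of $W_a$, counted with multiplicity. By \ref{W3} these numbers are real, and $\dim W_a-\mu_a$ is positive if $W_a$ is non-trivial and zero otherwise. The operators $\sigma(g)$ and $\iota(g)\sigma(g)$ are conjugate on $V_z$, so they have the same eigenvalues with multiplicity. Hence
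\[
\sum_a\lambda_a(\dim W_a-\mu_a)=0.
\]
As $z$ is active, there is an index $a$ with $W_a$ non-trivial and $\lambda_a\leq0$. Put $U=Y_a$. For some weight $[e]$ of $U$, written as in \ref{W2}, the real part of $\chi_i([e])$ is at most $0$. By \eqref{eq:h} we obtain $h_i(c(U))\geq|h_i(e)|\geq\frac14$.

Let $b=[c(U)]$, which is a weight of $U$. The $\zeta^b$-eigenspace of $\sigma(g)$ in $V_z$ has $W_a$ as a composition factor for $\iota$. It lies in the $\zeta^{z+b}$-eigenspace of $\rho(g)\sigma(g)$. The operator $\tau$ maps the latter onto $V_{z+b}$ and commutes with $\iota(H)$. So $z+b$ is active, which proves the claim.

The claim and \eqref{eq:decay} give $\frac14\leq n/(p-1)$, that is, $p\leq4n+1$. Put $t=5s^2+1$ and $\ell=64s^4$. It remains to show that $f<t\ell$, for then $\log q=f\log p\leq Cs^7$.

Suppose that $f\geq t\ell$. Starting from $[c(U_0)]$, apply the claim successively at the positions $i=0,\ell,\dots,(t-1)\ell$. This gives modules $U_1,\dots,U_t$. The vector
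\[
c=c(U_0)+c(U_1)+\dots+c(U_t)
\]
is such that $[c]$ is active, and $h_i(c)\geq\frac14$ at each of the $t$ chosen positions. By \ref{W1} its entries lie between $0$ and $7s^2n$, and at most $7s^3$ of them are non-zero.

Fix a chosen position $i$. Divide $i,\dots,i+\ell-1$ into $8s^3$ blocks of length $8s$. The vector $c$ vanishes on one of these blocks. By \eqref{eq:decay}, some $j$ with $i<j\leq i+\ell$ satisfies
\[
h_j(c)\leq2^{-8s}\cdot7s^2n<\tfrac14.
\]
Take the least $j>i$ with $h_j(c)<\frac14$. Then $h_{j-1}(c)\geq\frac14$, so \eqref{eq:h} gives
\begin{equation}\label{eq:window}
\frac1{4p}\leq h_j(c)<\frac14.
\end{equation}
Since $f\geq t\ell$, we obtain in this way $t$ distinct positions $j\in\ZZ/f$ that satisfy \eqref{eq:window}.

On the other hand, $[c]$ is a weight of an irreducible module $U'$ of dimension at most $n$. Write $[c]=[e]$ as in \ref{W2}. By \eqref{eq:h}, $h_j(e)-h_j(c)$ is an integer. At each position satisfying \eqref{eq:window} we therefore have
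\[
h_j(c(U'))\geq|h_j(e)|\geq\frac1{4p}>p^{-(s+4)}n.
\]
By \eqref{eq:decay}, $c(U')$ has a non-zero entry among the $s+4$ positions just below $j$. It has at most $s$ non-zero entries, so there are at most $s(s+4)\leq 5s^2$ such positions $j$. This contradicts the choice of $t$.
\end{proof}

Note that the dimension of $V$ itself plays no role. Only the dimensions of the composition factors matter, and these are controlled by the width.

\begin{corollary}\label{cor:field}
Let $P_4$ be an invariant quotient of $F_4$ of order at most $2^D$ and width at most $L$, where $D,L\geq2$. Then
\[
\beta(P_2)\leq\max\bigl(D,\,2^{C(\log L)^7}\bigr).
\]
\end{corollary}
\begin{proof}
By Lemma \ref{lem:simple}(b), there is an integer $n$ with $2\leq n\leq CL^2$ such that every simple section of $P_4$ has a faithful module of dimension at most $n$. Suppose that $P_2$ has a section $S_0=\PSL_2(q)$ or $\Sz(q)$. We may assume that $q>\max(D,n^2,11)$. Choose a subgroup $H\leq P_2$ that is a minimal cover of $S_0$.

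As $H$ is not solvable, $\iota(H)$ is non-trivial in some socle action $\Lambda_4\to\Aut(S)\wr\Sym(m)$ of $P_4$. Consider the images of $H$ under $\iota$, $\rho_3$ and $\rho_4$ in this action. They project trivially to $\Sym(m)$, because $m\leq D<q$. They then project trivially to $\Out(S)^m$, because $H$ is perfect. So all three lie in $S^m$.

Let $S^m$ act through its first factor on a faithful $S$-module of dimension at most $n$, and let $V$ be the induced module for $\Aut(S^m)$. The restriction of $V$ to $S^m$ is faithful, and it is a direct sum of modules of dimension at most $n$. By Lemma \ref{lem:relations} with $k=4$, Proposition \ref{prop:field} applies with $\rho=\rho_3$, $\sigma=\rho_4$, $\upsilon=\iota(x_4)$ and $\tau=\rho_4(x_3)$. Hence $\log q\leq C(\log L)^7$.
\end{proof}

\section{The growth functions}\label{sec:word}

Groups of small width and small field size satisfy a short common law. The construction combines powers by commutators and treats the solvable radical separately, as in \cite{BM11,KM,Thom}.

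\begin{lemma}\label{lem:law}
For all integers $D,L,B\geq2$ there is a non-trivial word $w\in F_2$ of length at most $(2^LBD)^C$ with the following property. If $X$ is a group with $|X|\leq2^D$, $\omega(X)\leq L$ and $\beta(X)\leq B$, then every homomorphism $F_2\to X$ kills $w$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:simple}(c) there is a power of two $m\leq(2^LB)^C$, independent of $X$, that bounds the orders of the automorphisms of all simple sections of $X$. Let $e=\lcm(1,\dots,L)$, so that $e\leq4^L$. Put $a=x_1^e$ and $b=x_2^e$. The words $b^ja^jb^{-j}$ with $1\leq j\leq m$ form a basis of a free group. Their balanced commutator $v$ is thus non-trivial, and it has length at most $3em^3$.

Fix a homomorphism $F_2\to X$. The group $X$ permutes the simple factors of the socle of $X/R(X)$. The product of the factors in one orbit is a chief factor of $X$, so each orbit has at most $L$ elements. Hence $a$ and $b$ normalise every factor $S$. The automorphism that $a$ induces on $S$ has some order $j\leq m$. Then $b^ja^jb^{-j}$ acts trivially on $S$, and so does $v$. Thus $v$ centralises the socle, and its image lies in $R(X)$.

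By Theorem \ref{thm:glasby} there is an integer $\delta\leq C\log D$, independent of $X$, that bounds the derived length of $R(X)$. Choose $x\in\{x_1,x_2\}$ not commuting with $v$. Then $x$ and $v$ freely generate a free group of rank two, so the words $x^jvx^{-j}$ with $1\leq j\leq2^\delta$ form a basis of a free group. Let $w$ be their balanced commutator. It is non-trivial and has length at most $4^\delta(3em^3+2^{\delta+1})$. Its image lies in the $\delta$th derived subgroup of $R(X)$, which is trivial.
\end{proof}

\begin{proposition}\label{prop:word}
For every integer $D\geq2$ there is a non-trivial word $w_D\in F_2$ of length at most $D^C$ that is trivial in every invariant quotient of $F_5$ of order at most $2^D$.
\end{proposition}
\begin{proof}
Let $P_5$ be such a quotient. By Proposition \ref{prop:width} we have $\omega(P_2)\leq\omega(P_4)\leq L$, where $L=\lceil C\log D\rceil$. As $(\log L)^7\leq C\log D$, Corollary \ref{cor:field} gives $\beta(P_2)\leq D^C$. These bounds depend only on $D$. Now apply Lemma \ref{lem:law} to $X=P_2$.
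\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Let $k\geq5$ and let $N$ be characteristic of index at most $2^D$ in $F_k$. Then $F_5/(N\cap F_5)$ is an invariant quotient of order at most $2^D$, so $w_D\in N$. Hence $\rf^{\mathrm{ch}}_{F_k}(n)>2^D$ whenever $n\geq D^C$, which gives the lower bound. The upper bound is in Proposition \ref{prop:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tf}]
Take $\Lambda=\Lambda_5$. Every element of $T_k$ sends each $x_j$ into $x_jF_{j-1}$, where $F_0=1$. Restriction to $F_{k-1}$ is therefore a split surjection $T_k\to T_{k-1}$ with kernel $\rho_k(F_{k-1})$. An inner automorphism that fixes $x_1$ and sends $x_2$ into $x_2F_1$ is trivial, so $\Lambda=F_5\rtimes T_5$. Thus $\Lambda$ is an iterated semidirect product of free groups of ranks $5,4,3,2,1$. In particular it is torsion-free and finitely presented.

Let $\varphi$ be a homomorphism from $\Lambda$ to a group of order at most $2^D$. The kernel of $\varphi\circ\iota$ is a $T_5$-invariant normal subgroup of $F_5$ of index at most $2^D$. So $\varphi$ kills $\iota(w_D)$. This element is non-trivial and has word norm at most $D^C$ for the generators $\iota(x_i)$ and $\rho_j(x_i)$. Hence $\rf_\Lambda(n)>2^D$ whenever $n\geq D^C$. The upper bound is again in Proposition \ref{prop:upper}.
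\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aut}]
Extending automorphisms by the identity on $x_6,\dots,x_k$ embeds $\Lambda_5$ in $\Aut(F_k)$. For $k\geq6$ the image contains no non-trivial inner automorphism, since such an automorphism cannot both fix $x_6$ and preserve $F_5$. So $\Lambda_5$ also embeds in $\Out(F_k)$. The result follows from Theorem \ref{thm:tf} and Lemma \ref{lem:basic}.
\end{proof}

With one generator fewer, the same arguments still give growth faster than any quasi-polynomial.

\begin{proposition}
For some $c>0$, the groups $\Aut(F_4)$ and $\Out(F_5)$ satisfy
\[
\rf(n)\succ\exp\bigl(\exp(c(\log n)^{1/7})\bigr).
\]
\end{proposition}
\begin{proof}
Let $P_4$ be an invariant quotient of order at most $2^D$. Proposition \ref{prop:width} gives $\omega(P_2)\leq C\log D$. Corollary \ref{cor:field}, with the trivial bound $L=D$, gives $\log\beta(P_2)\leq C(\log D)^7$. By Lemma \ref{lem:law}, a single non-trivial word of length at most $2^{C(\log D)^7}$ is trivial in all such quotients. We conclude as above, with $\Lambda_4$ in place of $\Lambda_5$.
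\end{proof}

For the full automorphism group, a gap remains between Theorem \ref{thm:aut} and Proposition \ref{prop:upper}. It arises because $F_k$ is exponentially distorted in $\Aut(F_k)$, while it is only polynomially distorted in $\Lambda_k$.

\begin{question}
Is $\rf_{\Aut(F_k)}$ bounded above by $\exp(n^{C_k})$ for some constant $C_k$? Is it superexponential for large $k$? Does Theorem \ref{thm:aut} hold for $\Aut(F_3)$ and $\Aut(F_4)$?
\end{question}

\appendix
\section{Estimates for simple groups}\label{sec:simple}

Here we verify Lemma \ref{lem:simple}. For the structure of the simple groups we refer to \cite{KL}. Part (a) is read off from the list of outer automorphism groups in \cite[Section 5.1]{KL}. For parts (b) and (c) we may ignore finitely many groups by enlarging $C$, since $\omega(S)\geq1$ and $\beta(S)\geq2$.

Let $S=\Alt(m)$ with $m\geq7$. It contains $\Sym(m-2)$, and hence the regular wreath product $\Alt(5)\wr\ZZ/l$ with $l=\lfloor(m-2)/5\rfloor$. The base group is a minimal normal subgroup of this wreath product, so
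\begin{equation}\label{eq:alt}
m\leq5\omega(\Alt(m))+6.
\end{equation}
The permutation module now gives (b). An element of $\Aut(S)=\Sym(m)$ has order at most the product of its cycle lengths, which is at most $2^m$. This gives (c).

Let $S$ be an exceptional group of Lie type over $\FF_q$, including the Suzuki and Ree groups. It has a faithful module of dimension at most $248$, and $|\Aut(S)|\leq q^C$. Either $S=\Sz(q)$ or $S$ has a section $\PSL_2(q)$, so $q\leq\beta(S)$. Both parts follow.

Finally let $S$ be a classical group whose natural module has dimension $m$ over $\FF_q$, or over $\FF_{q^2}$ in the unitary case. Then $S$ has a section $\PSL_2(q)$. If $m\geq6$ it also has a section $\PSL_r(q)$ with $r=\lfloor m/2\rfloor-1$, coming from the stabiliser of a totally singular subspace. Hence it has sections $\Alt(r)$ and $\PSL_2(q^{\lfloor r/2\rfloor})$. Together with \eqref{eq:alt} this yields
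\[
m\leq C\omega(S),\qquad q^m\leq\beta(S)^C.
\]
Conjugation on $m\times m$ matrices is a faithful representation of $S$, which gives (b). An element of $\GL_m(q^2)$ is a unit in an algebra with at most $q^{2m}$ elements, so its order is less than $q^{2m}$. By (a), every automorphism of $S$ has order at most $q^{Cm}$. This gives (c).

\begin{thebibliography}{99}

\bibitem{Bau} G. Baumslag. Automorphism groups of residually finite groups. \emph{J. London Math. Soc.} 38 (1963).

\bibitem{BR} K. Bou-Rabee. Quantifying residual finiteness. \emph{J. Algebra} 323 (2010).

\bibitem{BM11} K. Bou-Rabee and D. B. McReynolds. Asymptotic growth and least common multiples in groups. \emph{Bull. Lond. Math. Soc.} 43 (2011).

\bibitem{BM15} K. Bou-Rabee and D. B. McReynolds. Extremal behavior of divisibility functions. \emph{Geom. Dedicata} 175 (2015).

\bibitem{BM16} K. Bou-Rabee and D. B. McReynolds. Characterizing linear groups in terms of growth properties. \emph{Michigan Math. J.} 65 (2016).

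\bibitem{BS} K. Bou-Rabee and B. Seward. Arbitrarily large residual finiteness growth. \emph{J. Reine Angew. Math.} 710 (2016).

\bibitem{Bradford} H. Bradford. On the spectrum of residual finiteness growth functions. arXiv:2402.03556.

\bibitem{CLT} W. Y. Chen, A. Lubotzky and P. H. Tiep. Finite simple characteristic quotients of the free group of rank 2. Preprint, 2023.

\bibitem{Dar} A. Darbinyan. A robust family of residually finite groups; spectra of residual finiteness growth, computability properties, and other applications. With an appendix by A. Darbinyan and E. Rauzy. arXiv:2508.11973.

\bibitem{DFP} J. Der\'e, M. Ferov and M. Pengitore. Survey on effective separability. arXiv:2201.13327.

\bibitem{DFG} J. L. Dyer, E. Formanek and E. K. Grossman. On the linearity of automorphism groups of free groups. \emph{Arch. Math.} 38 (1982).

\bibitem{FT} W. Feit and J. Tits. Projective representations of minimum degree of group extensions. \emph{Canad. J. Math.} 30 (1978).

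\bibitem{FP} E. Formanek and C. Procesi. The automorphism group of a free group is not linear. \emph{J. Algebra} 149 (1992).

\bibitem{Gla} S. P. Glasby. The composition and derived lengths of a soluble group. \emph{J. Algebra} 120 (1989).

\bibitem{GPRV} S. P. Glasby, C. E. Praeger, K. Rosa and G. Verret. Bounding the composition length of primitive permutation groups and completely reducible linear groups. \emph{J. Lond. Math. Soc.} (2) 98 (2018).

\bibitem{Gro} E. K. Grossman. On the residual finiteness of certain mapping class groups. \emph{J. London Math. Soc.} (2) 9 (1974).

\bibitem{KM} M. Kassabov and F. Matucci. Bounding the residual finiteness of free groups. \emph{Proc. Amer. Math. Soc.} 139 (2011).

\bibitem{KMS} O. Kharlampovich, A. Myasnikov and M. Sapir. Algorithmically complex residually finite groups. \emph{Bull. Math. Sci.} 7 (2017).

\bibitem{KL} P. Kleidman and M. Liebeck. \emph{The Subgroup Structure of the Finite Classical Groups}. London Math. Soc. Lecture Note Series 129, Cambridge University Press, 1990.

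\bibitem{KP} T. Koberda and M. Pengitore. Linearity criteria for automorphism groups of malabelian groups. Preprint, 2025.

\bibitem{Kra} D. Krammer. The braid group $B_4$ is linear. \emph{Invent. Math.} 142 (2000).

\bibitem{LS} V. Landazuri and G. M. Seitz. On the minimal degrees of projective representations of the finite Chevalley groups. \emph{J. Algebra} 32 (1974).

\bibitem{Ste} R. Steinberg. Representations of algebraic groups. \emph{Nagoya Math. J.} 22 (1963).

\bibitem{Suz} M. Suzuki. On a class of doubly transitive groups. \emph{Ann. of Math.} 75 (1962).

\bibitem{Thom} A. Thom. About the length of laws for finite groups. \emph{Israel J. Math.} 219 (2017).

\bibitem{V24} L. Vandeputte. Arbitrary residual finiteness and conjugacy separability growth. arXiv:2410.11667.

\bibitem{V25} L. Vandeputte. Residual finiteness properties of some of Halls groups. arXiv:2508.16452.

\end{thebibliography}

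\end{document}
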